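\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage[a4paper, left=2.7cm, right=2.7cm, top=3.2cm, bottom=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ops}{\mathcal{C}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\isdef}{\coloneqq}

\begin{document}

\title{A dichotomy for the crystal problem\\ in classical lattice-gas models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finite sets of classical interaction potentials are guaranteed to produce crystals at zero temperature. The potentials may involve any number of particles and may include hard constraints. They are placed periodically on a lattice with arbitrary non-negative strengths. We show that there are exactly two possibilities. In the first, every model has a periodic ground state, in every dimension and even for summable interactions of infinite range. Moreover, finitely many periodic configurations account for its whole zero-temperature phase diagram, and for finite range its ground-state energy can be computed exactly. In the second, some two-dimensional finite-range model has no periodic ground state, and the ground-state energy problem is undecidable. The first possibility occurs precisely when several configurations can be merged into one, by a random and cyclically symmetric site-by-site vote, without raising the expected energy.
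\end{abstract}

\section{Introduction}

Why should a periodic interaction have a periodic ground state? This is the zero-temperature form of the crystal problem, and it has no general answer even for classical particles on a lattice~\cite{Radin1987}. Finite-range models in one dimension always have periodic ground states~\cite{RS1983}. Both assumptions are needed. Long-range repulsion on the line produces non-periodic ground states, and a phase diagram with infinitely many phases arranged in a devil's staircase~\cite{Hubbard1978,BB1982}. In the plane, Berger's aperiodic tiles~\cite{Berger1966} give nearest-neighbor models with no periodic ground state~\cite{Radin1985}.

Some kinds of interaction never behave in this way. Ferromagnetic bonds and external fields, however they are arranged within the unit cell, admit a periodic ground state. It is therefore natural to fix the kinds of potential that may be used, and to leave their positions and strengths free:
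\begin{quote}
\emph{For which finite sets of potentials does every periodic model built from them have a periodic ground state?}
\end{quote}
We answer this question completely. We first recall some work on which the answer builds.

For a \emph{finite} system, minimizing an energy built from a prescribed set of potentials is known as a valued constraint satisfaction problem. Its complexity is governed by random operations that do not increase the energy, called fractional polymorphisms~\cite{CCCJZ2013}. Thapper and \v{Z}ivn\'y classified the problems without hard constraints~\cite{TZ2016}, and Bulatov~\cite{Bulatov2017} and Zhuk~\cite{Zhuk2020} classified those with hard constraints only. By the work of Kozik and Ochremiak~\cite{KO2015} and of Kolmogorov, Krokhin and Rol\'{\i}nek~\cite{KKR2017}, every problem of the general kind is either solvable in polynomial time or NP-hard.

The idea that this boundary should reappear in \emph{infinite} periodic systems, as the boundary of decidability, goes back to Freedman~\cite{Freedman1998}, who compared periodic versions of 2-SAT and 3-SAT. Chen studied algebraic conditions under which periodic constraint problems remain solvable~\cite{Chen2005}. In symbolic dynamics, Kitchens and Schmidt proved that periodic points are dense in group subshifts~\cite{KS1989}, and Salo and T\"orm\"a studied subshifts with other algebraic structures~\cite{ST2012}. These works concern constraints that can all be satisfied at once. In the crystal problem, the terms of the Hamiltonian compete with one another.

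We show that the crystal problem has the same boundary as the finite optimization problem. On the crystalline side we obtain more than periodicity. The phase diagram has only finitely many periodic phases to account for, even when there are infinitely many coupling constants to vary. The proof has three ingredients:
\begin{enumerate}[label={\arabic*)}]
\item The theorem of Kolmogorov, Krokhin and Rol\'{\i}nek on the exactness of a linear programming relaxation~\cite{KKR2017}. We use it to remove the competition between the terms of an infinite system.
\item A periodic point theorem for sets of configurations that are closed under a cyclic operation. We prove it by combining invariant measures with the structure theory of Barto and Kozik~\cite{BK2012} and Zhuk~\cite{Zhuk2021}.
\item Gadgets from the algebraic theory of NP-hardness~\cite{KO2015,FZ2016,BOP2018}, which we adapt to encode tilings.
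\end{enumerate}

Section~\ref{sec:informal} explains the result and the argument informally. Section~\ref{sec:ingredients} sets up the models and the ingredients, which are put together in Section~\ref{sec:construction}. The dichotomy is stated in Section~\ref{sec:main}. The second ingredient is proved in Appendix~\ref{apx:periodic}.

\section{Informal description}
\label{sec:informal}

Take two configurations of an Ising ferromagnet, and toss a coin to choose between their pointwise maximum and their pointwise minimum. For every bond and every field, the expected energy of the outcome is at most the mean energy of the two inputs. Other potentials have other rules of this kind. Two-body constraints on binary spins survive a majority vote among three configurations, and parity constraints survive the addition of three configurations modulo~$2$. In each case the vote is unchanged when the voters are permuted cyclically. We call a set of potentials \emph{tame} if it has such a rule, and \emph{wild} otherwise.

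For a tame set, we first show that the ground-state energy is the value of a finite linear program. The program records which potentials act between which sublattices, but not the distances over which they act. This is why infinite range causes no difficulty. Its optimal face specifies a list of permitted patterns for each term, and the ground-state measures are exactly the invariant measures that use only these patterns. There are finitely many possible lists.

Next we let independent ground states vote. The outcome cannot have lower energy than the voters, and on average it does not have higher energy, so it is again a ground state. Thus the configurations that occur in ground states are closed under the vote. This forces one of them to be periodic. Its period may be much longer than that of the Hamiltonian. For example, the tame constraint $x(v)\neq x(v+2^k)$ on binary sequences forces a period divisible by~$2^{k+1}$.

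For a wild set, we build a finite cluster of sites whose minimal-energy states are the tables of all admissible voting operations. Since no such operation is cyclic, each table singles out one voter in a consistent way. This choice serves as a logical variable, and a periodic array of clusters can then imitate any set of Wang tiles.

\section{Ingredients of the proof}
\label{sec:ingredients}

\subsection{Models and averaging rules}

Let $A$ be a finite non-empty set of particle types. A \emph{potential} is a function $\varphi\colon A^k\to\QQ\cup\{+\infty\}$ with $k\geq1$. A \emph{language} is a finite set $\Phi$ of potentials.

The set of sites is $V\isdef\ZZ^d\times\{1,\dots,n\}$, on which $\ZZ^d$ acts by translation. The second coordinate of a site is its \emph{sublattice}. A \emph{$\Phi$-model} consists of $d$, $n$ and a finite or countable family of \emph{terms} $(\varphi_j,v_j)_{j\in J}$, where $\varphi_j\in\Phi$ and $v_j$ is a tuple of sites of the appropriate length. The model has \emph{finite range} if $J$ is finite. Given \emph{couplings} $w_j\geq0$ with $\sum_jw_j<\infty$, the formal Hamiltonian and the energy of one cell are
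\[
H(x)\isdef\sum_{g\in\ZZ^d}\sum_{j\in J}w_j\,\varphi_j\big(x(v_j+g)\big)\;,
\qquad
h_w(x)\isdef\sum_{j\in J}w_j\,\varphi_j\big(x(v_j)\big)\;.
\]
We use the convention $0\cdot\infty=\infty$, so a term with zero coupling still imposes its hard constraint.

Let $X\subseteq A^V$ be the set of configurations on which every translate of every term is finite. It is compact and translation-invariant, and $h_w$ is continuous on it. The \emph{ground-state energy} is
\[
e_0(w)\isdef\min_{\nu}\int h_w\,d\nu\;,
\]
where $\nu$ runs over the invariant probability measures on~$X$. We set $e_0(w)=\infty$ if $X$ is empty. The minimizers are the \emph{ground-state measures}. A configuration is \emph{periodic} if it has finitely many translates. It is a \emph{periodic ground state} if the uniform measure on these translates is a ground-state measure.

An \emph{operation} is a map $f\colon A^m\to A$. We apply operations to tuples and configurations coordinate by coordinate. An \emph{averaging rule} for $\Phi$, or fractional polymorphism, is a probability distribution $\omega$ on the operations of some arity $m$ such that
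\begin{equation}
\label{eq:averaging}
\sum_{f\in\supp\omega}\omega(f)\,\varphi\big(f(a^1,\dots,a^m)\big)\leq\frac1m\sum_{l=1}^m\varphi(a^l)
\end{equation}
for all $\varphi\in\Phi$ and all tuples $a^1,\dots,a^m$. Let $\Ops$ be the set of operations that have positive weight in some averaging rule. Each of them preserves~$X$. An operation is \emph{cyclic} if $m\geq2$ and
\[
f(a_1,a_2,\dots,a_m)=f(a_2,\dots,a_m,a_1)\qquad\text{for all }a_1,\dots,a_m\in A\;.
\]
The language $\Phi$ is \emph{tame} if $\Ops$ contains a cyclic operation, and \emph{wild} otherwise.

A \emph{clone} is a set of operations that contains the coordinate projections and is closed under composition. The next lemma is known~\cite{KO2015,KKR2017}, and we recall its short proof.

\begin{lemma}[Composing averaging rules]
\label{lem:clone}
The set $\Ops$ is a clone. If $\Phi$ is tame, then it has an averaging rule all of whose operations are cyclic.
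\end{lemma}

\begin{proof}
The uniform distribution on the projections of a given arity is an averaging rule. Suppose that $f,g_1,\dots,g_m$ are drawn independently from averaging rules, where $f$ has arity $m$ and the $g_l$ have a common arity. Two applications of~\eqref{eq:averaging} show that the law of $f(g_1,\dots,g_m)$ is an averaging rule. Hence $\Ops$ is a clone.

Now let $\omega$ give positive weight to a cyclic operation $f$ of arity~$m$. For an $m$-ary operation $g$, let $\hat g\colon A^m\to A^m$ be the map whose components apply $g$ to the $m$ cyclic shifts of the input. It commutes with the cyclic shift, and in particular preserves the diagonal. Draw $g_1,\dots,g_r$ independently from $\omega$ and put $F\isdef\hat g_r\circ\dots\circ\hat g_1$. By~\eqref{eq:averaging}, the law of a uniformly chosen component of $F$ is an averaging rule. If some $g_l$ equals $f$, then $F$ takes values in the diagonal and commutes with the shift, so its components are cyclic. The probability of this tends to~$1$ as $r\to\infty$. Any limit point of these averaging rules has the required property.
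\end{proof}

\subsection{Linear programming for finite systems}

Consider a finite set of sites, a set $D_v\subseteq A$ for each site $v$, and an energy $E(x)=\sum_jw_j\varphi_j(x(v_j))$ with finitely many terms from~$\Phi$. A \emph{fractional configuration} assigns a probability vector $p_v$ on $D_v$ to each site, and a probability vector $q_j$ on $\{a:\varphi_j(a)<\infty\}$ to each term. The $l$-th marginal of $q_j$ must be the vector assigned to the $l$-th site of~$v_j$. Its energy is $\sum_jw_j\langle q_j,\varphi_j\rangle$, where the bracket denotes expectation.

\begin{theorem}[Kolmogorov--Krokhin--Rol\'{\i}nek~\cite{KKR2017}]
\label{thm:kkr}
Suppose that $\Phi$ has an averaging rule whose operations are all cyclic and preserve every~$D_v$. Suppose also that, for every site $v$ and every $a\in D_v$, some $x\in\prod_uD_u$ has $x(v)=a$ and $E(x)<\infty$. Then the minimum of $E$ over $\prod_vD_v$ equals the minimal energy of a fractional configuration.
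\end{theorem}

In the terminology of~\cite{KKR2017}, the basic linear programming relaxation is exact on $(1,\infty)$-minimal instances. Here it is applied to $\Phi$ together with the unary constraints~$D_v$. Real non-negative couplings follow from positive rational ones by continuity. A site may be repeated within a term, since it can be split into copies joined by equality constraints.

\subsection{Periodic points under a cyclic operation}

\begin{theorem}[Closure under a cyclic operation]
\label{thm:periodic}
Let $M\subseteq A^V$ be non-empty, compact and translation-invariant. If $M$ is closed under a cyclic operation, then it contains a periodic configuration.
\end{theorem}

The proof is in Appendix~\ref{apx:periodic}. It matters for our application that $M$ need not be defined by finitely many local rules.

\subsection{Gadgets}

We regard an $m$-ary operation as a configuration on a finite set of sites indexed by~$A^m$. The following use of linear programming duality is standard; see~\cite{KO2015,FZ2016}.

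\begin{lemma}[Operations as minimizers]
\label{lem:gadget}
For each $m\geq1$ there is a finite sum $G_m$ of terms from $\Phi$ on the sites $A^m$, with non-negative rational couplings and finite minimum, whose minimizers are exactly the $m$-ary operations in~$\Ops$.
\end{lemma}

\begin{proof}
Let $I$ be the set of lists $i=(\varphi,a^1,\dots,a^m)$ with $\varphi\in\Phi$ and all $\varphi(a^l)$ finite. If $I$ is empty, the empty sum works. Otherwise, put
\[
\delta_i(g)\isdef\varphi\big(g(a^1,\dots,a^m)\big)-\frac1m\sum_l\varphi(a^l)\;.
\]
Consider the matrix game with payoff $\delta_i(g)$. The maximizing player chooses $i\in I$, and the minimizing player chooses among the operations $g$ for which every $\delta_i(g)$ is finite. A uniformly random projection guarantees payoff~$0$. Choosing $a^1=\dots=a^m$ to be a minimizer of $\varphi$ guarantees payoff at least~$0$. So the value is $0$, and the optimal strategies of the minimizing player are exactly the $m$-ary averaging rules.

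By strict complementarity~\cite{GT1956}, the maximizing player has a rational strategy $z$ for which $\sum_iz_i\delta_i(g)$ is zero when $g\in\Ops$ and positive for every other available~$g$. Take $G_m(g)\isdef\sum_iz_i\,\varphi(g(a^1,\dots,a^m))$. It is infinite on the operations excluded from the game.
\end{proof}

\begin{theorem}[Clones without cyclic operations~\cite{BK2012,BOP2018}]
\label{thm:bop}
Suppose that a clone on a finite set contains no cyclic operation. Then one can assign to each of its operations $g$, of arity $m$, an index $\xi(g)\in\{1,\dots,m\}$ such that
\[
g'(a_1,\dots,a_r)\equiv g(a_{\pi(1)},\dots,a_{\pi(m)})
\qquad\Longrightarrow\qquad
\xi(g')=\pi(\xi(g))
\]
for every map $\pi\colon\{1,\dots,m\}\to\{1,\dots,r\}$.
\end{theorem}

\section{Constructions: putting the ingredients together}
\label{sec:construction}

\subsection{Periodic ground states for a tame language}
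\label{sec:tame}

Let $\Phi$ be tame, and let $\omega$ be an averaging rule of arity $m$ supported on cyclic operations. Fix a $\Phi$-model with $X\neq\varnothing$. Until the last paragraph of this subsection, all couplings are strictly positive. We associate a finite linear program with the model.

\begin{enumerate}[label={(\roman*)}]
\item For each sublattice $i$, put $D_i\isdef\{x(0,i):x\in X\}$. The operations of $\omega$ preserve $X$, so they preserve~$D_i$.

\item The \emph{type} $\tau(j)$ of a term is the list $(\varphi_j,i_1,\dots,i_k)$, where $i_1,\dots,i_k$ are the sublattices of its sites. There are finitely many types. For each type $\tau=(\varphi_\tau,i_1,\dots,i_k)$ that occurs, put
\[
W_\tau\isdef\sum_{j:\,\tau(j)=\tau}w_j\;,
\qquad
R_\tau\isdef\{a\in D_{i_1}\times\dots\times D_{i_k}:\varphi_\tau(a)<\infty\}\;.
\]

\item Let $\Pi$ be the polytope of families $(p,q)$ of the following form. For each sublattice $i$ that occurs in a term, $p_i$ is a probability vector on~$D_i$. For each type $\tau$, $q_\tau$ is a probability vector on $R_\tau$ with marginals $p_{i_1},\dots,p_{i_k}$. The objective function is
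\[
L_w(p,q)\isdef\sum_\tau W_\tau\langle q_\tau,\varphi_\tau\rangle\;.
\]

\item Given an invariant measure $\nu$ on $X$, let $p^\nu_i$ be the law of $x(0,i)$, let $\nu_j$ be the law of $x(v_j)$, and put
\[
q^\nu_\tau\isdef\frac1{W_\tau}\sum_{j:\,\tau(j)=\tau}w_j\,\nu_j\;.
\]
By invariance, $(p^\nu,q^\nu)\in\Pi$. Moreover, $L_w(p^\nu,q^\nu)=\int h_w\,d\nu$.
\end{enumerate}

\begin{lemma}[A finite formula for the energy]
\label{lem:lp}
We have $e_0(w)=\min_\Pi L_w$.
\end{lemma}

\begin{proof}
Step (iv) gives $e_0(w)\geq\min L_w$. For the converse, fix a minimizer $(p,q)$, a finite set $J'\subseteq J$ and a cube $\Lambda\subseteq\ZZ^d$. Consider the finite system formed by the terms $(\varphi_j,v_j+g)$ with $j\in J'$ and $g\in\Lambda$, in which a site of sublattice $i$ takes values in~$D_i$. Restrictions of configurations in $X$ show that it satisfies the hypotheses of Theorem~\ref{thm:kkr}. Assigning $p_i$ to its sites and $q_{\tau(j)}$ to its terms gives a fractional configuration of energy $|\Lambda|\,L'$, where
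\[
L'\isdef\sum_{j\in J'}w_j\langle q_{\tau(j)},\varphi_j\rangle\;.
\]
Hence the finite system has a configuration of energy at most~$|\Lambda|\,L'$.

Extend this configuration arbitrarily to $V$, and average its shifts over~$\Lambda$. As $\Lambda$ grows, a subsequence of these measures converges to an invariant measure~$\nu_{J'}$. Under $\nu_{J'}$ the terms in $J'$ are almost surely finite, and their weighted sum has expectation at most~$L'$.

Now let $J'$ increase to $J$, and let $\nu$ be a limit point of the measures~$\nu_{J'}$. Then $\nu$ is invariant and carried by~$X$. Let $K$ bound the absolute values of all finite values of the potentials. For every finite $J''\subseteq J$, passing to the limit gives
\[
\int\sum_{j\in J''}w_j\varphi_j\big(x(v_j)\big)\,d\nu\leq L_w(p,q)+K\sum_{j\notin J''}w_j\;.
\]
Letting $J''$ increase to $J$, we obtain $\int h_w\,d\nu\leq L_w(p,q)$.
\end{proof}

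Let $S_\tau(w)\subseteq R_\tau$ be the union of the supports of $q_\tau$ over all minimizers of~$L_w$. Define
\[
Y(w)\isdef\big\{x\in X:\ x(v_j+g)\in S_{\tau(j)}(w)\ \text{ for all $j\in J$ and $g\in\ZZ^d$}\big\}\;.
\]
As $w$ varies, the sets $S_\tau(w)$ have finitely many possible values. Therefore so does~$Y(w)$.

\begin{lemma}[Ground states are described by permitted patterns]
\label{lem:patterns}
An invariant measure on $X$ is a ground-state measure if and only if it is carried by~$Y(w)$.
\end{lemma}

\begin{proof}
We claim that $z=(p,q)\in\Pi$ minimizes $L_w$ if and only if $\supp q_\tau\subseteq S_\tau(w)$ for all~$\tau$. One direction holds by definition. For the other, average finitely many minimizers to obtain a minimizer $z^*$ whose vectors $q^*_\tau$ have supports exactly~$S_\tau(w)$. Every coordinate that vanishes at $z^*$ then vanishes at $z$, since the $p_i$ are marginals of the~$q_\tau$. Hence $z^*+\varepsilon(z^*-z)\in\Pi$ for small $\varepsilon>0$. Minimality of $z^*$ gives $L_w(z)\leq L_w(z^*)$.

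By Lemma~\ref{lem:lp}, an invariant measure $\nu$ is a ground-state measure exactly when $(p^\nu,q^\nu)$ minimizes~$L_w$. Since all couplings are positive, the claim shows that this happens exactly when $\supp\nu_j\subseteq S_{\tau(j)}(w)$ for every~$j$. By invariance, this means $\nu(Y(w))=1$.
\end{proof}

\begin{lemma}[Voting among ground states]
\label{lem:voting}
The set $Y(w)$ contains a periodic configuration.
\end{lemma}

\begin{proof}
Let $M$ be the closure of the union of the supports of all ground-state measures. This is the lattice analogue of the Mather set~\cite{Mather1991}. It is non-empty, compact and invariant, and $M\subseteq Y(w)$ by Lemma~\ref{lem:patterns}.

Let $\mu_1,\dots,\mu_m$ be ground-state measures. For $f\in\supp\omega$, let $\mu_f$ be the image of $\mu_1\otimes\dots\otimes\mu_m$ under~$f$. It is an invariant measure on $X$, so $\int h_w\,d\mu_f\geq e_0(w)$. On the other hand, \eqref{eq:averaging} gives
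\[
\sum_f\omega(f)\int h_w\,d\mu_f\leq\frac1m\sum_l\int h_w\,d\mu_l=e_0(w)\;.
\]
So every $\mu_f$ is a ground-state measure. Its support contains $f(x^1,\dots,x^m)$ whenever $x^l\in\supp\mu_l$ for all~$l$. By continuity, $M$ is closed under~$f$. Theorem~\ref{thm:periodic} provides a periodic configuration in~$M$.
\end{proof}

Choose one periodic configuration from each of the finitely many sets $Y(w)$, and call the resulting finite set~$\mathcal P$. By Lemma~\ref{lem:patterns}, $\mathcal P$ contains a periodic ground state for every choice of positive couplings.

Finally, let $w$ be non-negative, and approximate it in $\ell^1$ by positive couplings. Some element of $\mathcal P$ is a ground state along a subsequence of the approximations. The functions $h_w$ converge uniformly on $X$, so this element is a ground state for $w$ as well.

\subsection{Tilings from a wild language}
\label{sec:wild}

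Let $\Phi$ be wild. Choose a unary operation in $\Ops$ with the smallest possible image. A suitable power $e$ of it satisfies $e\circ e=e$. Put $B\isdef e(A)$. By minimality, $e\circ u$ restricts to a permutation of $B$ for every unary $u\in\Ops$.

The restrictions to $B$ of the operations $e\circ g$, with $g\in\Ops$, form a clone $\Ops_B$ on~$B$. If one of them were cyclic, then $e(g(e(a_1),\dots,e(a_m)))$ would be a cyclic operation in~$\Ops$. Hence Theorem~\ref{thm:bop} gives an index map $\xi$ for~$\Ops_B$.

Given a finite set $T$ of Wang tiles, we construct a two-dimensional $\Phi$-model.

\begin{enumerate}[label={(\roman*)}]
\item Encode the tile at each point of $\ZZ^2$ by finitely many Boolean variables. With auxiliary variables, every Boolean relation can be expressed by clauses of the form ``exactly one of $v_1,v_2,v_3$ is true''~\cite{Schaefer1978}. We thus obtain a translation-invariant formula with finitely many variables and clauses per cell, in which we may assume that every variable occurs. It is satisfiable if and only if $T$ tiles the plane, and a periodic solution gives a periodic tiling.

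\item For each variable $v$, create sites $s_v(a,b)$ with $a,b\in B$. For each clause $C$, create a copy of the gadget $G_3$ of Lemma~\ref{lem:gadget}, with sites $s_C(a,b,c)$ for $a,b,c\in A$.

\item For each clause $C=(v_1,v_2,v_3)$ and all \emph{distinct} $a,b\in B$, make the identifications
\[
s_C(b,a,a)=s_{v_1}(a,b)\;,\qquad
s_C(a,b,a)=s_{v_2}(a,b)\;,\qquad
s_C(a,a,b)=s_{v_3}(a,b)\;.
\]
Each site of a clause is used at most once, so every identification class is finite.

\item The same identifications with $a=b$ could merge infinitely many sites. Instead, for each $b\in B$ and each $l\in\{1,2,3\}$, we join $s_C(b,b,b)$ to $s_{v_l}(b,b)$ by a \emph{link}. A link consists of two copies of~$G_1$. They share new sites at all indices other than $b$, and their sites of index $b$ are the two sites being joined.
\end{enumerate}

This is a finite-range $\Phi$-model with rational couplings, computable from~$T$. Call a configuration \emph{perfect} if it minimizes every copy of $G_1$ and~$G_3$.

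\begin{lemma}[Perfect configurations and tilings]
\label{lem:perfect}
A perfect configuration exists if and only if $T$ tiles the plane. If a periodic perfect configuration exists, then $T$ has a periodic tiling.
\end{lemma}

\begin{proof}
Suppose that the formula has a solution. At $s_v(a,b)$, put $b$ if $v$ is true and $a$ if it is false. On the gadget of a clause, put the projection onto the position of its true variable. On each copy of $G_1$, put the identity. These choices agree on shared sites. Since projections belong to $\Ops$, the configuration is perfect.

Conversely, let $x$ be perfect, and let $y$ be obtained by applying $e$ at every site. In a link of index $b$, the values of $y$ at the indices in $B$ describe two permutations of~$B$. They agree outside $b$, so they agree at $b$ too. Thus $y$ takes equal values at linked sites.

For $a,b,c\in B$, put $g_v(a,b)\isdef y(s_v(a,b))$ and $g_C(a,b,c)\isdef y(s_C(a,b,c))$. Then $g_C\in\Ops_B$, and for all $a,b\in B$, including $a=b$,
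\[
g_{v_1}(a,b)=g_C(b,a,a)\;,\qquad
g_{v_2}(a,b)=g_C(a,b,a)\;,\qquad
g_{v_3}(a,b)=g_C(a,a,b)\;.
\]
Hence $g_{v_l}\in\Ops_B$, and $\xi(g_{v_l})=2$ if and only if $\xi(g_C)=l$. Declare $v$ to be true when $\xi(g_v)=2$. This satisfies every clause. The decoding commutes with translations, so it preserves periodicity.
\end{proof}

Let $\theta$ be the sum of the minima of the gadgets belonging to one cell. Every invariant measure has energy at least $\theta$, with equality exactly when it is carried by perfect configurations. The perfect configurations form a compact invariant set, which carries an invariant measure if it is non-empty. Therefore
\begin{equation}
\label{eq:threshold}
e_0\leq\theta\quad\Longleftrightarrow\quad T\text{ tiles the plane,}
\end{equation}
and in this case every periodic ground state is perfect.

\section{The dichotomy}
\label{sec:main}

The linear program of Lemma~\ref{lem:lp} depends on the sets $D_i$, which we have not shown how to compute. Its value can nevertheless be found.

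\begin{theorem}[Exact computation of the energy]
\label{thm:computation}
Let $\Phi$ be tame. There is an algorithm that, given a finite-range $\Phi$-model with rational couplings $w$, computes $e_0(w)$ as an element of $\QQ\cup\{\infty\}$.
\end{theorem}

\begin{proof}
The set $X$ is closed under a cyclic operation. By Theorem~\ref{thm:periodic}, it is either empty or contains a periodic configuration. Following Wang~\cite{Wang1961}, we decide which by searching in parallel for a finite set of constraints that cannot be satisfied and for a periodic element of~$X$.

Suppose that $X\neq\varnothing$. Lemma~\ref{lem:lp} extends to non-negative couplings by continuity. Solving the linear program for every possible choice of the sets $D_i$ gives a finite list of rational numbers that contains~$e_0(w)$. It remains to approximate $e_0(w)$ from both sides.

The energies per cell of the periodic elements of $X$ are upper bounds, and one of them is exact by Section~\ref{sec:tame}. For a cube $\Lambda$, the number
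\[
\ell_\Lambda\isdef\frac1{|\Lambda|}\min_{x\in A^V}\sum_{g\in\Lambda}\sum_{j\in J}w_j\varphi_j\big(x(v_j+g)\big)
\]
is computable, and $\ell_\Lambda\leq e_0(w)$. Average the shifts of a minimizer over $\Lambda$, and let $\Lambda$ grow. Every limit point is an invariant measure on $X$, which shows that $\ell_\Lambda\to e_0(w)$. We improve both bounds until only one number of the list lies between them.
\end{proof}

We can now collect the results of the previous sections.

\begin{theorem}[Dichotomy for the crystal problem]
\label{thm:main}
Let $\Phi$ be a language.
\begin{enumerate}[label={\textup{(\alph*)}}]
\item Suppose that $\Phi$ is tame. For every $\Phi$-model with $X\neq\varnothing$, in any dimension and of any range, there is a finite set of periodic configurations that contains a ground state for every summable choice of non-negative couplings. In particular, $e_0$ is the minimum of finitely many linear functions of the couplings. For finite-range models with rational couplings, $e_0$ is rational and can be computed exactly.

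\item Suppose that $\Phi$ is wild, and let $d\geq2$. Then some $d$-dimensional finite-range $\Phi$-model with rational couplings has finite ground-state energy and no periodic ground state. Moreover, it is undecidable whether a given $d$-dimensional finite-range $\Phi$-model with rational couplings has ground-state energy at most a given rational number.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) was proved in Section~\ref{sec:tame} and Theorem~\ref{thm:computation}. For part (b) with $d=2$, recall Berger's theorems that aperiodic tile sets exist and that it is undecidable whether a tile set tiles the plane~\cite{Berger1966}. The two claims follow from Lemma~\ref{lem:perfect} and~\eqref{eq:threshold}. For $d>2$, place a separate copy of the model in every translate of a coordinate plane.
\end{proof}

\section{Discussion}

A set of potentials guarantees periodic ground states exactly when it is tame. By~\cite{KO2015,KKR2017,Bulatov2017,Zhuk2020}, the energy of finite systems can be minimized in polynomial time for tame languages, and doing so is NP-hard for wild ones. Thus, if $\mathrm P\neq\mathrm{NP}$, the potentials capable of forcing non-periodic order are exactly those with a hard ground-state problem. Theorem~\ref{thm:main} itself uses no complexity assumption. It also shows that two-dimensional finite-range models are a complete test. If they all crystallize, then neither higher dimension nor infinite range can destroy periodic ground states or produce a devil's staircase.

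The theorem classifies languages, and it does not decide whether an individual model from a wild language has a periodic ground state. It also concerns zero temperature only. A tame model may have non-periodic ground states alongside the periodic ones, and our argument does not say which are selected by entropy at low temperature.

One case is left open. In one dimension, some wild languages fail to crystallize once infinite range is allowed~\cite{Hubbard1978}. We do not know whether all of them do. Our gadgets use auxiliary sites for each constraint, and a finite unit cell has room for only finitely many of them.

\appendix

\section{Periodic points under a cyclic operation}
\label{apx:periodic}

Here we prove Theorem~\ref{thm:periodic}. We shrink the sets of values available at the sites, keeping them periodic, until they are singletons. The case analysis is modeled on the proof of the cyclic terms theorem of Barto and Kozik~\cite{BK2012}, in the form refined by Zhuk and presented in~\cite[Theorem~4.1.8]{Brady2022}. There the set of sites is finite. An invariant measure lets us control the absorbing sets in our infinite system, and the affine case uses duality in the manner of Kitchens and Schmidt~\cite{KS1989}.

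\subsection{Algebraic preliminaries}

An \emph{algebra} will be a finite set $C$ with a cyclic operation $f$ that is \emph{idempotent}, meaning $f(a,\dots,a)=a$. Its \emph{term operations} are the members of the clone generated by~$f$. A \emph{subuniverse} of $C$, or of a power of $C$, is a subset closed under~$f$. A subset of a power is \emph{subdirect} if it projects onto $C$ at every coordinate. A \emph{congruence} is an equivalence relation that is a subuniverse of~$C^2$. The algebra is \emph{simple} if $|C|\geq2$ and its only congruences are equality and~$C^2$.

Let $t$ be a ternary term operation. A subuniverse $R'$ \emph{$t$-absorbs} a subuniverse $R\supseteq R'$ if $t(a,b,c)\in R'$ whenever $a,b,c\in R$ and at least two of them lie in~$R'$.

\begin{theorem}[Simple algebras; Zhuk~\cite{Zhuk2020,Zhuk2021}, see also~\cite{Brady2022}]
\label{thm:zhuk}
Every simple algebra $C$ has at least one of the following properties.
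\begin{enumerate}[label={\textup{(\alph*)}}]
\item $C$ has the structure of a vector space over a prime field, in which $a-b+c$ is a term operation.
\item For every $k$, a subdirect subuniverse of $C^k$ equals $C^k$ unless its projection onto some two distinct coordinates is the graph of a bijection.
\item For some ternary term operation $t$, a non-empty proper subuniverse $t$-absorbs~$C$.
\end{enumerate}
\end{theorem}

Property (c) combines Zhuk's binary absorbing and central cases, both of which give ternary absorption. Property (b) is the polynomially complete case in the absence of these two.

For $B\subseteq C$ and $R\subseteq C^2$, write $R[B]\isdef\{c:(b,c)\in R\text{ for some }b\in B\}$. Two facts follow directly from the definitions. If $B$ $t$-absorbs $C$ and $R$ is a subdirect subuniverse, then $R[B]$ $t$-absorbs~$C$. If $R'_l$ $t$-absorbs $R_l$ for each $l$, then the composition of the relations $R'_l$ $t$-absorbs the composition of the~$R_l$.

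We also need a special case of the principle that absorption preserves connectivity~\cite{BK2012}.

\begin{lemma}[Absorbing relations have no traps]
\label{lem:trap}
If a subdirect subuniverse $R$ $t$-absorbs $C^2$, then no non-empty proper subset $B\subseteq C$ satisfies $R[B]\subseteq B$.
\end{lemma}

\begin{proof}
View $R$ as a directed graph, in which every vertex has an incoming and an outgoing edge. Suppose that $R[B]\subseteq B$. Walking forward in $B$, we find a vertex $b\in B$ on a directed cycle. Walking backward outside $B$, we find a vertex $c\notin B$ on a directed cycle. Replacing $R$ by a power, we may assume $(b,b),(c,c)\in R$.

Apply $t$ to the three triples of pairs
\[
\big((b,b),(b,b),(b,c)\big),\qquad
\big((b,b),(b,c),(c,c)\big),\qquad
\big((b,c),(c,c),(c,c)\big).
\]
By absorption, the results lie in~$R$. They form a directed path $b\to t(b,b,c)\to t(b,c,c)\to c$, which contradicts $c\notin B$.
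\end{proof}

\subsection{Shrinking all sites at once}

\begin{lemma}[Periodic reduction]
\label{lem:reduction}
Let $C$ be an algebra with $|C|\geq2$. Let $G\cong\ZZ^d$ act on a set $U$ with finitely many orbits, not necessarily freely. Let $Y\subseteq C^U$ be a non-empty, compact, $G$-invariant subuniverse. Then there are proper subuniverses $B_v\subseteq C$, for $v\in U$, that are constant on the orbits of a finite-index subgroup of $G$ and satisfy $Y\cap\prod_vB_v\neq\varnothing$.
\end{lemma}

\begin{proof}
We may replace $C$ by a simple quotient and $Y$ by its image, since preimages of proper subuniverses are proper subuniverses. We make two further reductions.

\medskip
\noindent\emph{A measure of full support.}
Let $\mu_0$ be a $G$-invariant probability measure on~$Y$. Enumerate the term operations as $t_1,t_2,\dots$, and let $\mu_k$ be the law of $t_k$ applied to independent samples from~$\mu_0$. The measure $\mu\isdef\sum_{k\geq1}2^{-k}\mu_k$ is invariant. Its support is the closure of the subuniverse generated by $\supp\mu_0$, so it is a subuniverse of~$Y$. Replace $Y$ by this support.

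At any site where the projection of $Y$ is now proper, take that projection as $B_v$, and project the site away. If no sites remain, we are done. We may thus assume that $Y$ is subdirect and carries an invariant measure $\mu$ of full support.

\medskip
\noindent\emph{Removing bijections.}
Let $R_{vv'}$ be the projection of $Y$ onto the sites $v,v'$. Write $v\sim v'$ if it is the graph of a bijection. This is a $G$-invariant equivalence relation. Let $H_v$ be the stabilizer of the class of~$v$. For $h\in H_v$, there is a permutation $\pi_h$ of $C$ with $y(v+h)=\pi_h(y(v))$ for all $y\in Y$. By invariance of $Y$, the map $h\mapsto\pi_h$ is a homomorphism. Let $K_v$ be its kernel.

The finite group $H_v/K_v$ lies in the finitely generated abelian group~$G/K_v$, so it meets some finite-index subgroup trivially. The groups $H_v$ and $K_v$ depend only on the orbit of~$v$. Hence there is a finite-index subgroup $G'\leq G$ with $G'\cap H_v\subseteq K_v$ for every~$v$. Any two equivalent sites in the same $G'$-orbit then carry equal values in every $y\in Y$.

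For each $G'$-orbit of classes, choose one $G'$-orbit of sites that meets these classes. Define the value of a class to be the common value at its chosen sites. This identifies $Y$, equivariantly for $G'$, with a subdirect subuniverse of~$C^{U/\sim}$. The value at any original site is obtained from the value of its class by an automorphism of $C$, which depends only on the $G'$-orbit of the site. It therefore suffices to prove the lemma for the classes. Renaming $G'$ as $G$, we may assume that no $R_{vv'}$ with $v\neq v'$ is the graph of a bijection.

\medskip
We now go through the cases of Theorem~\ref{thm:zhuk}.

\medskip
\noindent\emph{Case (a).}
Here $Y$ is a closed affine subspace over some~$\FF_p$. Let $\mathcal M$ be the space of restrictions to $Y$ of the affine $\FF_p$-valued functions that depend on finitely many sites. It is a finitely generated module over the ring~$\FF_p[G]$. Finitely generated modules over finitely generated commutative rings are residually finite. So the constant function $1$ survives in a finite quotient module of~$\mathcal M$. Choose a linear functional $\lambda$ that factors through this quotient and has $\lambda(1)=1$.

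The values of $\lambda$ on the coordinate functions define a configuration $y$ with finite $G$-orbit. It satisfies every affine equation that holds on~$Y$. Since $Y$ is closed, $y\in Y$. Take $B_v\isdef\{y(v)\}$.

\medskip
\noindent\emph{Case (b).}
Every finite projection of $Y$ is full, so $Y=C^U$. Take the same singleton at every site.

\medskip
\noindent\emph{Case (c).}
Fix $t$, and let $\mathcal B$ be the non-empty family of non-empty proper subuniverses that $t$-absorb~$C$. A \emph{walk} is a sequence of sites in which consecutive sites are distinct. We first show that there is an $N$ such that
\begin{equation}
\label{eq:walks}
\text{along every walk of length at least $N$, the relations $R_{vv'}$ compose to $C^2$.}
\end{equation}
For $v\neq v'$, view $R_{vv'}$ as a bipartite graph. Its connected components induce a congruence on each side. Since $C$ is simple and $R_{vv'}$ is not a bijection, the graph is connected. Therefore, for every non-empty proper subset $B\subseteq C$, the inclusion
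\[
\{y\in Y:y(v)\in B\}\subseteq\{y\in Y:y(v')\in R_{vv'}[B]\}
\]
is strict. Both sets are clopen and $\mu$ has full support, so the second has strictly larger measure. As there are finitely many orbits, the numbers $\mu(y(v)\in B)$ take only finitely many values. Hence every singleton expands to $C$ within a bounded number of steps along any walk. This proves~\eqref{eq:walks}.

We now impose restrictions one orbit at a time, without changing $G$ again. Suppose that $Y'\neq\varnothing$ has been obtained from $Y$ by restricting the values on some orbits to sets in~$\mathcal B$. We start with $Y'=Y$. Then $Y'$ is compact and invariant, and it $t$-absorbs~$Y$. Let $U'$ be the set of sites at which $Y'$ still projects onto~$C$. If $U'$ is empty, the projections of $Y'$ are the required sets~$B_v$.

Otherwise, for $v,v'\in U'$, let $R'_{vv'}$ be the corresponding projection of~$Y'$. It is subdirect and $t$-absorbs~$R_{vv'}$. We claim that there are $v\in U'$ and $B\in\mathcal B$ such that
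\begin{equation}
\label{eq:free}
R'_{vv'}[B]=C\qquad\text{for all }v'\in U'\setminus\{v\}\;.
\end{equation}
If not, there are an infinite walk $v_0,v_1,\dots$ in $U'$ and sets $B_k\in\mathcal B$ with $B_{k+1}=R'_{v_kv_{k+1}}[B_k]$. Choose $k$ and $l\geq k+N$ with $B_k=B_l$. The composition of the relations $R'$ from $v_k$ to $v_l$ is subdirect, and it $t$-absorbs $C^2$ by~\eqref{eq:walks}. It maps $B_k$ onto itself, contradicting Lemma~\ref{lem:trap}.

Fix $v$ and $B$ as in~\eqref{eq:free}. By invariance, for any one or two sites in the orbit of $v$, some element of $Y'$ takes values in $B$ at those sites. The same holds for every finite subset $F$ of the orbit, by induction on~$|F|$. Indeed, if $|F|\geq3$, choose three distinct sites of~$F$. For each of them, choose an element of $Y'$ with values in $B$ on the rest of~$F$. Applying $t$ to these three elements gives an element of $Y'$ with values in $B$ on all of~$F$.

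By compactness, restricting the whole orbit of $v$ to $B$ leaves $Y'$ non-empty. This removes at least one orbit from $U'$, so the process ends after finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Let $M$ be closed under the cyclic operation~$f$. We first make $f$ idempotent. Put $u(a)\isdef f(a,\dots,a)$, and choose $r\geq1$ with $u^{2r}=u^r$. On $A'\isdef u^r(A)$, the operation $f'\isdef u^{2r-1}\circ f$ is cyclic and idempotent. The compact invariant set $M\cap(A')^V$ is closed under $f'$, and it is non-empty because it contains~$u^r(M)$. So we may assume that $f$ is idempotent.

We now allow $M$ to be invariant only under a finite-index subgroup $G\leq\ZZ^d$. For each site $v$, let $M_v\subseteq A$ be the projection of $M$ at~$v$. It is a subuniverse. If all $M_v$ are singletons, then $M$ consists of a single $G$-invariant configuration, which is periodic.

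Otherwise, let $C$ be a set of largest size among the $M_v$, and let $U\isdef\{v:M_v=C\}$. Apply Lemma~\ref{lem:reduction} to the projection of $M$ onto $U$, and replace $M$ by
\[
\{x\in M:x(v)\in B_v\text{ for all }v\in U\}\;.
\]
The new set is a non-empty compact subuniverse, invariant under a finite-index subgroup. The set $C$ no longer occurs as a projection, and every newly occurring projection has smaller size than~$C$. Since $A$ has finitely many subsets, all projections are singletons after finitely many repetitions.
\end{proof}

\end{document}
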